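\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\git}{/\!\!/}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\head}[1]{\bigskip\noindent\textbf{#1}\ }

\begin{document}

\title{The Cotangent Bundle of an Orbit Space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let a Lie group $G$ act properly on a manifold $Q$. We prove that the reduced space of $T^*Q$ at zero momentum, with its Poisson algebra of smooth functions, depends only on the smooth structure of $Q/G$. Lerman, Montgomery and Sjamaar conjectured this in 1993. There is no restriction on the isotropy groups.

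The proof passes through two further results. The first is that the symplectic quotient of $T^*V$ is a normal variety, for every real representation $V$ of a compact group. The second characterises the symmetric tensors on an orbit space that lift to invariant tensor fields. It extends Schwarz's lifting theorem for vector fields to all degrees.
\end{abstract}
\tableofcontents

\section{Introduction}

If $G$ acts freely and properly on $Q$, then the reduced space $J^{-1}(0)/G$ of the lifted action is the cotangent bundle $T^*(Q/G)$. It can therefore be built from the orbit space alone. If the action is not free, $J^{-1}(0)/G$ is a stratified symplectic space \cite{SL91}. Lerman, Montgomery and Sjamaar proposed to regard it as the cotangent bundle of the singular space $Q/G$. They conjectured that this is well defined: proper actions with diffeomorphic orbit spaces should have isomorphic reduced spaces \cite[Conjecture 3.7]{LMS93}.

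The difficulty is that very different actions can have the same orbit space. For example, $E_7$ on $\R^{112}$ and $SU(6)$ on $\R^{40}$ do. The smooth functions on the reduced space come from the joint invariants of position and momentum, and there is no evident way to transfer these from one action to the other.

Singular cotangent bundle reduction was the motivation for Schmah's cotangent bundle slice theorem \cite{Sch04}, later extended to all momenta in \cite{RT14}. Such theorems give local models in terms of isotropy representations, and Schmah left the global structure of the reduced space as an open problem. Its stratification at zero momentum was described in \cite{PRS07}.

The conjecture has been approached from two ends. For polar actions, Chen and Ou \cite{CO17} identified the reduced space with that of a section, using the restriction theorem of Joseph and Tevelev \cite{Jos97,Tev00,Men16}. For $2$-large representations, whose orbit spaces have no boundary, the algebraic counterpart follows from work of Schwarz \cite{Sw95}, Herbig, Schwarz and Seaton \cite{HSS20}, and Fu and Liu \cite{FL26}. In that case the complex zero level of $J$ is a normal complete intersection. In general it may be reducible, non-reduced and of excess dimension.

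We prove the conjecture in full. There are three results, each used to prove the next.
\begin{itemize}
\item For every real representation of a compact Lie group, the invariant polynomials restricted to the real zero level of $J$ form a normal ring (Theorem \ref{normal}). As a consequence, the conjecture of \cite{HSS20} on symplectic singularities holds for all these cotangent lifts.
\item A symmetric contravariant tensor on $Q/G$ lifts to a smooth invariant tensor field on $Q$ exactly when it satisfies one vanishing condition along the strata of codimension one (Theorem \ref{lift}). In degree one this is Schwarz's lifting theorem \cite{Sw80}.
\item Every diffeomorphism of orbit spaces has a canonical cotangent lift, which is a Poisson diffeomorphism of the reduced spaces (Theorem \ref{main}).
\end{itemize}

Section \ref{prelim} collects background material. Section \ref{leaves} studies the leaves of the complex reduced space, and shows that extending a function from a leaf of codimension two is a problem in codimension four. In Section \ref{finite} we use this to extend functions from one irreducible component to the next. Section \ref{stages} treats reduction in stages. Section \ref{sectnormal} proves normality by induction. The plan of that induction, in which simple factors of small index are divided out first, is borrowed from \cite{Sw80}, and it relies on published lists of representations. Section \ref{smooth} passes to smooth functions.

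\head{Conventions:} Manifolds are finite-dimensional and second countable. Varieties are complex. For a compact group $K$, the symbol $\git K$ denotes the affine quotient by $K_\C$. We write $K^0$ for the identity component and $N(\Gamma)$ for a normaliser. For two representations, $V\approx V'$ means that they are isomorphic up to trivial summands.

\section{Preliminaries}\label{prelim}

\noindent\textbf{Orbit Spaces and Reduced Spaces}\ Put $\bar Q=Q/G$ and $\mathcal P=J^{-1}(0)/G$. Their smooth functions are those induced by invariant smooth functions on $Q$ and $T^*Q$. Consider a tube $G\times_KO$ in $Q$, where $O$ is a ball in an orthogonal representation $V$ of a compact group $K$. The part of $\mathcal P$ above the tube is the reduced space of $K$ acting on $T^*O$, with the same functions and bracket. This is the case $z=0$ in \cite[Section 5]{Sch04}.

The \emph{slice} at a point is the pair $(L,U)$, where $L$ is the isotropy group and $U$ is the nontrivial part of the normal space to the orbit. The codimension of the corresponding stratum of $\bar Q$ is the cohomogeneity $\dim U/L$.

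The cotangent bundle of the principal stratum is dense in $\mathcal P$. It suffices to check this for a representation. If $J(q,p)=0$, then $J(q+tp,p)=0$. For small $t\ne0$ the isotropy group of $q+tp$ fixes $p$, so $p$ is the gradient at $q+tp$ of an invariant function $f$. Now approximate by $(q',\nabla f(q'))$ with $q'$ principal.

\head{The Linear Problem} Let $K$ be compact and act orthogonally on $V$. Let $H$ be a principal isotropy group, and put $h=\dim H$ and $n=\dim V/K$. Extend $J$ to the complexification $W=V_\C\oplus V_\C$ of $T^*V$. Let $Z\subset W$ be its zero scheme, $Z_\R$ the set of real points, and $N$ the Zariski closure of $Z_\R$. Define
\[
X=V_\C\git K,\qquad Y=Z\git K,\qquad M=N\git K,\qquad R=\C[M].
\]
Thus $R$ is the ring of invariant polynomials restricted to $Z_\R$. We write $R(V,K)$, $M(V,K)$ and so on when necessary.

In each Luna stratum $X'\subset X$, the images of real points of the same isotropy type are Zariski dense \cite[\S5]{Sw80}. Let $(L,U)$ be their slice. The cotangent lift of Luna's slice theorem \cite{Lun73} gives, \'etale locally over $X$ near $X'$,
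\begin{equation}\label{luna}
Y\cong T^*X'\times Y(U,L),\qquad M\cong T^*X'\times M(U,L).
\end{equation}
In particular $M$ is the closure in $Y$ of the open set $T^*X_{\rm pr}$ lying over the principal stratum. It is an irreducible component of $Y$, of dimension $2n$.

Normality of $R$ passes to slices, to products of representations, and from $K^0$ to $K$. If a normal subgroup $K'$ has the same orbits as $K$, then $R(V,K')=R(V,K)$, because $K$ acts trivially on $T^*X_{\rm pr}$.

If $V$ is polar, with section $\fa$ and Weyl group $\Pi$, then $R=\C[\fa\oplus\fa]^\Pi$ \cite{Tev00,Men16,CO17}, which is normal. All representations of cohomogeneity at most two are polar. For the isotropy representation of a symmetric space we also have $Y=M$ as sets, since a closed orbit of commuting pairs meets $\fa_\C\oplus\fa_\C$ \cite{Ric88}.

For a closed subgroup $\Gamma\subset K$, the real zero level for $N(\Gamma)$ acting on $V^\Gamma$ is $Z_\R^\Gamma$. Hence there is a restriction map $R(V,K)\to R(V^\Gamma,N(\Gamma))$.

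\begin{lemma}\label{restrict}
If $\Gamma\subset H$, the restriction map is injective. It is an isomorphism if $\Gamma$ is a principal isotropy group of a closed normal subgroup $K'$ for which $R(V,K')$ is normal.
\end{lemma}

\begin{proof}
Injectivity holds because $K\cdot Z_\R^H$ is dense in $Z_\R$. For $K'=K$, the map is finite by \cite{Lun75}. It is birational because the two representations have the same $X$ \cite{LR79}. So it is an isomorphism when $R$ is normal. In general, apply this to $K'$ and average over $N(\Gamma)$, using $K=K'N(\Gamma)$.
\end{proof}

\head{Wall Groups and Small Factors} A \emph{wall group} is a subgroup $\Gamma\cong SU(2)$ that is normal in $L^0$, for some slice $(L,U)$ with $U\cong\HH$ as a $\Gamma$-module. When $h=0$ these give the $S^3$ strata of \cite{Sw80}.

\begin{lemma}\label{generic}
Let $T\subset K$ be closed and connected, and suppose that $V\approx\fk/\mathfrak t\oplus E$ as $T$-modules.

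(i) If $E=0$ then $\dim T\le h$, and equality implies that $T$ is conjugate to $H^0$.

(ii) If $h=0$, $T\cong SU(2)$ and $E=\HH$, then $T$ is a wall group.
\end{lemma}

\begin{proof}
Choose a point of $V^T$ with minimal isotropy, and let $(L,U)$ be its slice. Then $U^T=0$, so $U$ is the nontrivial part of $\fl/\mathfrak t\oplus E$. Therefore
\[
\dim U/L=\dim U-\dim L+h\le h-\dim T+\dim E,
\]
and both claims follow.
\end{proof}

Consider the invariant quadratic form $\beta(\xi)=\operatorname{tr}_\fk(\operatorname{ad}\xi)^2-\operatorname{tr}_V\xi^2$. It is nonnegative on the centre of $\fk$, and it restricts to the corresponding form of every slice. A simple factor of $K$ is \emph{small} if $\beta$ is negative on it. This means that its Dynkin index on $V$ is less than that of its adjoint representation.

On a wall group, $\beta$ is half the Killing form, so wall groups occur only when there is a small factor. On $\fh$, it is the Killing form of $\fh$, because $V\approx\fk/\fh$. Hence, if there is no small factor, $\fh$ is abelian and lies in the null space of $\beta$.

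Now let $K$ be simple and $V^K=0$. The following facts can be read from the Dynkin indices and from Tables 1 and 2 of \cite{GKW21}. Up to automorphisms, the small representations with $h=0$ are
\begin{equation}\label{table}
\begin{array}{ll}
SU(m):\ (m-1)\C^m,\ \ \Lambda^2\C^m+\C^m & SU(4):\ \R^6+2\C^4\\
Sp(m):\ m\HH^m,\ \ \Lambda^2_0+\HH^m & G_2:\ 3\R^7\\
Spin(7):\ a\R^7+(4-a)\R^8,\ a\le3 & Spin(10):\ 3\R^{10}+\C^{16}\\
Spin(8):\ a\R^8+b\R^8_++c\R^8_- & Spin(11):\ \HH^{16}\\
Spin(9):\ (6-2b)\R^9+b\R^{16},\ b\ge1 & Spin(12):\ \R^{12}+\HH^{16}.
\end{array}
\end{equation}
For $Spin(8)$ we require $a+b+c=5$ and $a,b,c\le4$. The symbol $\Lambda_0^2$ denotes the traceless Hermitian quaternionic matrices. For each entry, $X$ is an affine space \cite{Sw78}.

The other small representations have $h\ge3$. They are sums of vector representations of $SO(m)$, proper summands of the entries of \eqref{table}, and
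\[
F_4:\ \R^{26},\ 2\R^{26},\qquad E_6:\ \C^{27},\qquad E_7:\ \HH^{28}.
\]
If $K$ is simple but not small, and $h\ge2$, then $V$ is the adjoint representation or $\Lambda^3\C^6$ for $SU(6)$.

The next lemma is read from the classification in low cohomogeneity \cite{HL71,Str96}.

\begin{lemma}\label{low}
Let a connected group $L$ act effectively on $U$, with cohomogeneity at most two and principal isotropy of dimension at most one. Then one of the following holds.

(a) There is no wall group, and up to trivial summands $U$ is the isotropy representation of a symmetric space.

(b) $L=SU(2)\times SU(3)$ and $U=\C^2\otimes\C^3$.

(c) $U=\HH\oplus U'$, where $U'$ has dimension at most four and cohomogeneity at most one. A normal wall group of $L$ acts on $\HH$ and fixes $U'$.
\end{lemma}

In case (c) with finite principal isotropy, $U'$ is $0$, $\R$, $\C$ or $\HH$. If $U'=\HH$, then $Sp(1)\times Sp(1)$ acts either by the \emph{product action} $(ax,by)$ or by the \emph{twisted action} $(axb^{-1},by)$. In the twisted action the wall groups are the first factor and the diagonal.

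\head{Symplectic Singularities} A normal variety has \emph{symplectic singularities} if its smooth locus carries a symplectic form that extends regularly to a resolution. It is then canonical and Gorenstein \cite{Bea00}. On a canonical variety, the sheaf of a $\mathbf Q$-Cartier Weil divisor is Cohen--Macaulay \cite[Corollary 5.25]{KM98}.

\section{Leaves and symplectic normal spaces}\label{leaves}

Let $x\in Z$ have a closed orbit. After moving $x$, its isotropy group is $L_\C$ for some $L\subset K$. As an $L$-module, the symplectic normal space at $x$ is obtained from $2V_\C$ by removing $2(\fk/\fl)_\C$. Comparing multiplicities gives
\[
V\cong\fk/\fl\oplus U\oplus\R^d,\qquad U^L=0,
\]
and the normal space is $T^*U_\C\oplus\C^{2d}$. So it is again a cotangent lift of a real representation. We call $(L,U)$ the slice at $x$.

By the complex Hamiltonian slice theorem \cite{Los06}, a saturated analytic neighbourhood of the orbit is modelled on
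\begin{equation}\label{model}
K_\C\times_{L_\C}\big(\fl_\C^\circ\times T^*U_\C\times\C^{2d}\big).
\end{equation}
Hence $Y$ is locally $Y(U,L)\times\C^{2d}$. The connected components of the isotropy type strata of $Y$ are its symplectic \emph{leaves}. There are finitely many, and the one through $x$ has dimension $2d$. Note that
\begin{equation}\label{count}
\dim U-\dim L=n-h-d.
\end{equation}

\begin{lemma}\label{basic}
(i) The principal isotropy of $(L,U)$ has dimension at most $h$.

(ii) The preimage in $Z$ of a leaf of dimension $2d$ has dimension at most $\dim V+d$.

(iii) The normalisation of the closure $C$ of a leaf has symplectic singularities.
\end{lemma}

\begin{proof}
(i) Apply Lemma \ref{generic}(i) to the identity component of that principal isotropy group.

(ii) The fibre of $Z(U,L)$ over the origin is a finite union of sets $L_\C\cdot(E_+\cap Z(U,L))$, where $E_+$ is the positive weight space of a one-parameter subgroup. Each $E_+$ is isotropic, and on the zero level the orbit directions are null for the symplectic form. So the fibre is isotropic and has dimension at most $\dim U$. Add $\dim K/L+2d$.

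(iii) Let $E$ be a prime divisor on a resolution $\hat C$ of $C$. In $Z\times_Y\hat C$, take the closure of the union of the closed orbits over the leaf. It is closed and invariant, so it maps onto the quotient $\hat C$. Cutting it down and resolving, we obtain a smooth variety $T$ with compatible maps to $Z$ and $\hat C$, such that $T\to\hat C$ is generically finite and some divisor of $T$ dominates $E$.

The reduced form pulls back on $T$ to the pull-back of the symplectic form of $W$, which is regular. A pole along $E$ would persist on such a cover, so there is none. The form is nondegenerate on the smooth locus of the normalisation, because the complement of the leaf has codimension at least two.
\end{proof}

Call a leaf \emph{real} if it meets the zero section $X\subset M$. By \eqref{luna}, its slice is the slice at a point of $V$, and the local model can be chosen so that $M$ corresponds to $M(U,L)\times\C^{2d}$. This last property holds along the whole leaf, since the leaf is connected and the model is a product.

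\begin{lemma}\label{real}
(i) No divisor of $M$ maps into the strata of $X$ of codimension two or more.

(ii) A leaf of codimension two in the closure of a real leaf is real.
\end{lemma}

\begin{proof}
Let $F$ be a divisor or leaf that contradicts the statement. Let $M'$ be $M$ in case (i), and the closure of the real leaf in case (ii). By \eqref{luna} we may assume that $V^K=0$, that $F$ lies over $0\in X$, and that $\dim M'\ge4$.

The group $SL_2(\C)$ acts on pairs $(q,p)$, with momentum map $m=(q\cdot q,\ q\cdot p,\ p\cdot p)$, and it preserves the leaves. The variety $M'$ contains the image of a real orthonormal pair. So $m$ is dominant on $M'$, and the generic orbit in $M'$ has dimension three. The fixed set injects into $M'\git SL_2(\C)$, and therefore has codimension at least three. We obtain a contradiction by showing that $F$ is fixed.

First, $F$ is stable. This is clear in case (ii). If it failed in case (i), the translates of $F$ would be dense in $M$. Then, for every $(q,p)\in N$, some combination $aq+bp$ with $(a,b)\ne0$ would lie in the null cone of $V_\C$. For a real orthonormal pair this combination must be a multiple of $q\pm ip$. But $J(q,p)=0$ says that $q\pm ip$ has minimal norm in its orbit, so by Kempf--Ness it is not in the null cone.

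Since $q\cdot q$ vanishes on the stable set $F$, so does $m$. In case (ii), $F$ is a leaf, so the Hamiltonian vector fields of $m$ vanish on it. In case (i), $F$ meets the open leaf in a hypersurface, along which these fields span at most a line. An orbit of $SL_2(\C)$ in an affine variety cannot have dimension one. So $F$ is fixed in both cases.
\end{proof}

The next lemma is our main tool for extending functions.

\begin{lemma}\label{extend}
Let $C$ be an affine variety with symplectic singularities. Let $D$ be a reduced union of components of its singular locus, each of codimension two. Let $F\subset D$ be closed and of codimension at least six in $C$. Then every regular function on $D\setminus F$ extends to $C$.
\end{lemma}

\begin{proof}
It suffices to show that $H^1(C\setminus F,I_D)=0$. On a $\mathbf Q$-factorial terminalisation of $C$, let $E$ be the sum of the exceptional divisors over $D$. The sections of $\OO(-E)$ are the functions that vanish on $D$. Run the $(-E)$-minimal model program over $C$, which is possible by \cite{BCHM10} because the canonical class is trivial. It does not change these sections.

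We obtain a crepant morphism $\pi:C'\to C$ and a $\mathbf Q$-Cartier divisor $E'$, with $-E'$ relatively nef and $\pi_*\OO(-E')=I_D$. Kawamata--Viehweg vanishing \cite[Theorem 1-2-5, Remark 1-2-6]{KMM87} gives $R^i\pi_*\OO(-E')=0$ for $i>0$. The sheaf $\OO(-E')$ is Cohen--Macaulay. Provided that $\pi^{-1}F$ has codimension at least three, it follows that
\[
H^1(C\setminus F,I_D)=H^1(C'\setminus\pi^{-1}F,\OO(-E'))=H^1(C',\OO(-E'))=0.
\]

To check the codimension we may replace $C'$ by a terminalisation. This is smooth in codimension two, and its smooth locus is symplectic. Suppose that $\pi^{-1}F$ has a component $T$ of codimension at most two. The symplectic form then has generic rank at least $\dim C-4$ on $T$. By functoriality of the pull-back of reflexive forms \cite{Keb13}, its restriction to $T$ comes from $\pi(T)$. So its rank is at most $\dim C-6$, a contradiction.
\end{proof}

\section{Finite principal isotropy}\label{finite}

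In this section $h=0$. By Lemma \ref{basic}(i) and \eqref{count}, a leaf of dimension $2n-2c$ has a slice of cohomogeneity $c$. By Lemma \ref{basic}(ii), $Z$ is a complete intersection, and the preimage of such a leaf has codimension at least $c$ in $Z$. Since $Z$ is smooth over the leaves with $c=0$, it is reduced, and $Y$ has pure dimension $2n$.

If $c=1$, then $(L^0,U)$ is $(1,\R)$, $(U(1),\C)$ or $(SU(2),\HH)$. In the first two cases $Z(U,L)$ is normal. In the third we speak of a \emph{wall leaf}. Here $T^*U_\C=\C^2\otimes\C^4$, where $\C^4$ carries a quadratic form, and $Z(U,L)$ is the union of the spaces $\C^2\otimes\Lambda$ with $\Lambda$ an isotropic plane. There are two families of such planes. Accordingly
\[
Y(\HH,SU(2))=\Sigma=\Sigma_+\cup\Sigma_-\subset\Lambda^2\C^4
\]
consists of two copies of $\C^2/\pm1$, lying in complementary subspaces. A function on $\Sigma$ is a pair of functions that agree at the origin.

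\begin{lemma}\label{glue}
Suppose that $h=0$.

(i) A function on the normalisation $\tilde Y$ is regular on $Y$ if and only if its two values along each wall leaf agree.

(ii) If $Y$ is reducible, each of its components contains a wall leaf.

(iii) If $K$ has no small factor, then $Z=N$ as schemes.
\end{lemma}

\begin{proof}
The complete intersection $Z$ is Cohen--Macaulay. So functions extend across subsets of codimension two, which gives (i). Being a cone, $Z$ is also connected in codimension one, which gives (ii). In (iii) there are no wall leaves, so $Z$ is normal and connected, hence irreducible.
\end{proof}

\noindent\textbf{Labelling the branches.} The two branches along a wall leaf can be distinguished globally. Let $x$ be a point with closed orbit over the leaf, and put $\Gamma=L^0$. The space $\operatorname{Hom}_\Gamma(\C^2,W)$ is quadratic, and $\C^4$ is its reduction by the isotropic subspace $\operatorname{Hom}_\Gamma(\C^2,\fk_\C\cdot x)$. So isotropic planes in $\C^4$ lift to maximal isotropic subspaces of $\operatorname{Hom}_\Gamma(\C^2,W)$. Call a branch \emph{positive} if its planes lift to the family containing $\operatorname{Hom}_\Gamma(\C^2,V_\C\oplus0)$, and \emph{negative} otherwise.

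This rule is $K_\C$-invariant and continuous. By Lemma \ref{real}(ii), every wall leaf in $M$ is real. Evaluating at a point $(q,0)$, we see that along such a leaf $M$ consists of the positive branch only.

\begin{proposition}\label{simple}
If $K$ is connected and simple, and $h=0$, then $R$ is normal.
\end{proposition}

\begin{proof}
We extend a given function $s$ on the normalisation $\tilde M$ to all of $Y$. Let $Y^\circ$ be the union of the leaves of codimension at most four.

\emph{Local models.} Consider a leaf of codimension four in the closure of a wall leaf. By Lemma \ref{generic}(ii) its slice has a wall group, so it is of type (c) in Lemma \ref{low}. The twisted action does not occur. Indeed $\beta$ agrees on its two wall groups, and so would vanish on the second factor, whereas $\beta$ is definite on the simple algebra $\fk$. Up to a smooth factor and a finite quotient, there are therefore two models.
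\begin{itemize}
\item[(A)] $U'=\R$ or $\C$. Then $Y$ consists of two pieces, one from each cone of $\Sigma$, which meet along the normal surface $Y(U',L^0/\Gamma)$.
\item[(B)] $U'=\HH$, with the product action. Then $Y=\Sigma\times\Sigma$.
\end{itemize}
In both models each wall group $\Gamma$ is normal in $L^0$. The labelling rule therefore makes sense, and is continuous, at all nearby $\Gamma$-fixed points of $Z$. So we may name the cones in each factor $\Sigma$ in such a way that $\Sigma_+$ always gives the positive branch.

\emph{Ordering the components.} For a function $f$ on $\tilde Y$, let $\delta f$ be its value on the negative branch minus its value on the positive branch, along each wall leaf. By Lemma \ref{glue}(i), the kernel of the sheaf map $\delta$ is $\OO_Y$. The equation $\delta f=1$ is solvable locally on $Y^\circ$: in each model, take the number of negative factors of a branch. The complement of the preimage of $Y^\circ$ has codimension at least three in $Z$, so $H^1(Y^\circ,\OO_Y)=0$. Hence there is a solution over $Y^\circ$, and it extends to $\tilde Y$.

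Take its part of degree zero under scaling. This assigns a constant to each irreducible component of $Y$, and we call its real part the \emph{height}. Along each wall leaf, the negative branch is higher by one than the positive branch.

\emph{Extension.} We define functions $s_C$ on the normalised components $C$, in order of increasing height. Let $D\subset C$ be the closure of the wall leaves along which $C$ is the negative branch. For $C=\tilde M$ the set $D$ is empty, and we take $s_C=s$. For any other $C$, the functions already chosen on the positive branches prescribe a function on a dense open subset of $D$.

This function is regular on the part of $D$ over $Y^\circ$. On a branch with one negative factor, $D$ is normal and the function is locally bounded. On the branch $\Sigma_-\times\Sigma_-$ of model (B), $D$ is the union of the two axes, and we need the two prescribed values at the origin to agree. They come from $\Sigma_+\times\Sigma_-$ and $\Sigma_-\times\Sigma_+$. By the earlier steps, both equal the value on $\Sigma_+\times\Sigma_+$.

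The variety $C$ is singular along $D$, so Lemmas \ref{basic}(iii) and \ref{extend} provide $s_C$. By Lemma \ref{glue}(i), the functions $s_C$ together form a regular function on $Y$. Its restriction to $M$ is $s$.
\end{proof}

\section{Reduction in stages}\label{stages}

If a normal subgroup contains all the wall groups, we can reduce by it first and keep only the component $M$ of the result. This removes the extra branches before the second reduction.

\begin{proposition}\label{stage}
Let $K$ be connected and $h\le1$. Let $K_1$ be a closed connected normal subgroup that has finite principal isotropy and contains every wall group. If $R(V,K_1)$ is normal, then so is $R(V,K)$.
\end{proposition}

\begin{proof}
The variety $M_1=M(V,K_1)$ is Cohen--Macaulay, by Lemma \ref{basic}(iii). Put $K_2=K/K_1$. Form the Koszul complex of the $K_2$ momentum map on $M_1$, and let $\mathcal K$ be its invariant part. This is a complex of coherent sheaves on $M_1\git K_2$, in degrees $\le0$. Its cohomology is supported on the image $Y_1$ of $N(V,K_1)\cap Z$, and $M\subset Y_1\subset Y$.

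\emph{Step 1: depth.} Let $F\subset M$ be a closed union of leaves of dimension at most $2d$. All fibres of $N(V,K_1)\to M_1$ have dimension at least $\dim K_1$. So by Lemma \ref{basic}(ii), the part of the zero level in $M_1$ that lies over $F$ has codimension at least $\dim K_2+n-h-d$. The Koszul complex has length $\dim K_2$. Therefore
\begin{equation}\label{depth}
H^i_F(\mathcal K)=0\qquad\text{for }i<n-h-d.
\end{equation}

\emph{Step 2: near a leaf of $M$ of codimension at most $2+2h$, the variety $M$ is normal and equals $Y_1$.} Let $(L,U)$ be the slice. It has cohomogeneity at most two, by \eqref{count}. We first show that $M$ corresponds to $M(U,L)$ in the local model. This gives normality, because $U$ is polar.

For a real leaf there is nothing to prove. Otherwise $h=1$ and the codimension is four, by Lemma \ref{real}(ii). A local branch of $M$ gives a four-dimensional component $C$ of $Y(U,L)$. The identity component of its generic isotropy group is a circle $T$, with $U\approx\fl/\mathfrak t$. By Lemmas \ref{generic}(i) and \ref{basic}(i), $T$ is the identity component of a principal isotropy group of $U$. So $C$ is the finite image of a component of $Y'=Y(U^T,N_L(T)/T)$, to which Lemma \ref{glue} applies. If $Y'$ were reducible, $C$ would contain a leaf of dimension two. Two applications of Lemma \ref{real}(ii) would then make the given leaf real. Hence $Y'$ is irreducible, and $C=M(U,L)$.

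Put $L_1=L\cap K_1$ and $L_2=L/L_1$. Reducing \eqref{model} by $K_1$ gives a bundle with fibre $Y(U,L_1)$ over a smooth base. Since $M_1$ is normal, it corresponds to a single component of $Y(U,L_1)$. That component contains the points $(q,0)$, so it is $M(U,L_1)$. Thus $Y_1$ corresponds to the image of $N(U,L_1)\cap Z(U,L)$. The wall groups of $(L,U)$ belong to leaves of codimension two in $M$. These leaves are real, so the wall groups lie in $L_1$.

Now apply Lemma \ref{low} to $L^0$. In case (a), $Y(U,L)=M(U,L)$ as sets. In case (b), $L_1$ contains $SU(3)$. The first fundamental theorem identifies $M(U,SU(3))$ with $M(\C^2\otimes\C^2,U(2))$, compatibly with $SU(2)$, and we are back in case (a).

In case (c), the $\HH$-components of $q$ and $p$ are linearly dependent on $N(U,L_1)$, so they contribute nothing to the momentum. On $N(U,L_1)\cap Z(U,L)$ the $U'$-components are then dependent too. For $\dim U'\le3$ this holds because $L^0$ acts through $SO(U')$. For $\dim U'=4$ it holds because $L_1$ contains a second wall group, so that $L_1^0$ and $L^0$ have the same orbits. The two dependence conditions define $N(U,L)$. Thus $Y_1=M$ locally in every case.

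\emph{Step 3: the cohomology of $\mathcal K$.} Let $M^\circ$ be the union of the leaves of codimension at most two in $M$, and let $F=M\setminus M^\circ$. Near $M^\circ$, the complex $\mathcal K$ is quasi-isomorphic to the invariant Koszul complex for $L_2$ acting on $M(U,L_1)\times\C^{2d}$. There are three cases.
\begin{itemize}
\item $L_1^0$ and $L^0$ have the same orbits. Then $\dim L_2=h$ and the differential is zero.
\item $U=\C$ and $L_1$ is finite. The equations are $q\wedge p$ and $h$ zeros.
\item $U=\R^3$, $\fl=\mathfrak{so}(3)$ and $L_1$ is finite. The equations $q\times p$ generate a prime ideal of height two, whose syzygies are freely generated by $q$ and $p$. The invariant homology consists of the even functions on $\C^2$ in degree $0$ and the odd functions in degree $-1$.
\end{itemize}
So on $M^\circ$ we have $\mathcal H^0(\mathcal K)=\OO_M$, the sheaf $\mathcal L=\mathcal H^{-1}(\mathcal K)$ is reflexive, and there is no other cohomology. On the open leaf, $\mathcal L$ is zero or is the line bundle with fibre $\fh_\C$, whose square is trivial. It therefore extends to a Cohen--Macaulay sheaf on $\tilde M$. As $F$ has codimension at least four, $H^1(M^\circ,\mathcal L)=H^2(M^\circ,\mathcal L)=0$. The same holds over any affine open subset of $M$.

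\emph{Step 4: extension.} Let $s$ be a function on $\tilde M$. By Step 3 it lifts uniquely to a degree zero hypercohomology class of $\mathcal K$ along $M^\circ$. By Step 2, $M^\circ$ is open and closed in $Y_1\setminus F$, so we may extend the class by zero to the complement of $F$. The obstruction to extending it across $F$ lies in $H^1_F(\mathcal K)$. If $h=0$, this module vanishes by \eqref{depth}.

If $h=1$, let $F'\subset F$ be the union of the leaves of codimension at least six. By \eqref{depth}, $H^i_F(\mathcal K)=0$ for $i<1$. So the submodule of $H^1_F(\mathcal K)$ supported on $F'$ is $H^1_{F'}(\mathcal K)$, which is zero. Near a point of $F\setminus F'$, Step 2 shows that $s$ is the restriction of a regular function on $M_1\git K_2$. By the uniqueness in Step 3, that function extends our class locally. The obstruction is thus supported on $F'$, and vanishes.

Hence $s$ comes from $H^0(\mathcal K)$, which is a quotient of $\C[W]^K$.
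\end{proof}

\section{A normality theorem}\label{sectnormal}

\begin{theorem}\label{normal}
For every orthogonal representation $V$ of a compact Lie group $K$, the ring $R(V,K)$ is normal. The variety $M(V,K)$ has symplectic singularities and is graded Gorenstein.
\end{theorem}

The second sentence follows from the first by Lemma \ref{basic}(iii), since the top power of the symplectic form has degree $\dim M$.

To prove normality, take a counterexample for which $(h,\dim V,\dim K)$ is lexicographically minimal. We may assume that $K$ is connected and effective, that $V^K=0$, and that the representation is not a product.

\head{Groups that are not simple.} Suppose first that $K$ is not simple. We show that only $SU(m)\times SU(m)$ on $\C^{m\times m}$ remains.

\emph{Step 1.} Every proper closed connected normal subgroup $K'$ has finite principal isotropy. Indeed $R(V,K')$ is normal by minimality, so otherwise Lemma \ref{restrict} would lower $h$. Consequently $\fh$ injects into the Lie algebra of every simple or circle quotient of $K$.

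\emph{Step 2.} No proper normal subgroup $K'$ acts, up to trivial summands, as
\begin{gather*}
SU(m)\text{ on }(m-1)\C^m,\qquad Sp(m)\text{ on }\Lambda_0^2+\HH^m,\\
Sp(m)\times Sp(l)\text{ on }\HH^{m\times l}+\HH^m\quad(l=m\text{ or }m-1).
\end{gather*}
In each case there is a group of scalars $A=U(1)$ or $Sp(1)$, normalised by $K$, such that $K'A$ has the same orbits as $K'$. Replacing $K$ and $K'$ by $KA$ and $K'A$ changes neither ring. Now $K'A$ has a principal isotropy group $\Gamma$ of positive dimension. By Lemma \ref{restrict} we may pass to $N(\Gamma)/\Gamma$ acting on $V^\Gamma$. This lowers $\dim V$ without increasing $h$.

\emph{Step 3.} No normal subgroup, proper or not, acts as one of
\begin{equation}\label{quat}
\begin{array}{ll}
Sp(m)^2\text{ on }\HH^{m\times m}, & Sp(m)\times Sp(l)\text{ on }\HH^{m\times l}+\HH^m\ \ (l=m,\,m-1),\\
Sp(2)^2\text{ on }\HH^{2\times2}+\Lambda^2_0,\quad & Sp(2)^3\text{ on }\HH^{2\times2}+\HH^{2\times2}.
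\end{array}
\end{equation}
In the last entry the two summands share one factor. Proper subgroups are excluded by Steps 1 and 2, so suppose that $K$ itself acts in this way.

By the singular value decomposition, every orbit contains a tuple of real matrices. Hence conjugation by unit quaternions preserves each orbit, and at a principal real tuple all normal vectors are real. So $R$ injects into the ring for the corresponding orthogonal groups acting on real matrices. That ring is normal, by minimality. It is generated by traces of products \cite{Pro76}, and these extend as real parts of quaternionic traces. The two rings are therefore equal, a contradiction.

\emph{Step 4.} By Step 1, each small factor acts as an entry of \eqref{table}, and by Step 2 it is not $SU(2)$. Suppose that another simple factor $K'$ acts nontrivially on the same summand. Consider its action on the generators of the invariants of the small factor. There are two possibilities.
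\begin{itemize}
\item The entry is $Sp(m)$ on $\HH^{m\times m}$, with $m\ge2$. The generators form a Hermitian matrix, on which $K'$ has index $2m-2$ times its embedding index in $Sp(m)$. This is below the adjoint index only if $K'$ is a standard $Sp(l)$ with $l\ge m-1$. If $K'$ has rank at least two, it is above the adjoint index unless $K'$ is a standard $Sp(l)$.
\item For the other remaining entries, $K'$ has rank one. The generators contain a $K'$-irreducible summand of dimension at least three. It comes from a Gram matrix or, for $Spin(11)$ and $Spin(12)$, from the polarised quartic invariant. So the index is at least the adjoint index.
\end{itemize}
Two small factors sharing a summand would thus form the first entry of \eqref{quat}. So the small factors act on separate summands. Their product $K_1$ is a proper subgroup, and $R(V,K_1)$ is normal.

The quotient $V_\C\git K_1$ is the complexification of an orthogonal representation $\bar V$ of $K_2=K/K_1$. The image of $V$ has interior points in $\bar V$, so the principal isotropy algebra of $\bar V$ is $\fh$. Let $\bar\beta$ be the form $\beta$ of $\bar V$.

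We claim that $\bar\beta\ge0$. By the list above, a small factor for $\bar V$ would be an $Sp(l)$ acting on Hermitian $m\times m$ matrices, with $l=m$ or $m-1$. For $l=m-1$ it could act on nothing else. For $l=m$ it could act in addition only on $\HH^m$ or, if $m=2$, on a second $\Lambda^2_0$. Together with the adjacent small factors, it would give an entry of \eqref{quat}.

\emph{Step 5: $h\le1$.} By Proposition \ref{stage}, there must be a wall group $\Gamma\not\subset K_1$. Let $v$ be a point with slice $(L,\HH)$ and $\Gamma\subset L$. The group $L\cap K_1$ commutes with $\Gamma$, so it acts on $\HH$ through a subgroup of $Sp(1)$ of dimension at most one. A nontrivial subgroup of this kind has a singular quotient, whereas $V_\C\git K_1$ is smooth. So $v$ is principal for $K_1$, and $V\cong\fk_1\oplus\bar V$ as $\Gamma$-modules. Then $\bar\beta=\beta<0$ on $\Gamma$, a contradiction.

\emph{Step 6: $h\ge2$.} Since $\bar\beta\ge0$, the algebra $\fh$ is abelian and null for $\bar\beta$. By Step 1, $K$ is semisimple, all its factors have rank at least two, and $\bar\beta=0$.

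If $K_2$ were simple, it would act on the summand of some small factor. By Step 4 it would be $Sp(l)$, with $\Lambda_0^2\subset\bar V$. This contradicts the list of representations with $h\ge2$ that are not small.

So $K_2$ has several factors. Two of them act on a common irreducible summand of $\bar V$, since $\fh$ injects into each. For a nontrivial irreducible complex representation of a simple group, multiply the dimension by the index and divide by the adjoint index. The result is $1/2$ for the standard representation of $SU(m)$, is $m/(m+1)$ for that of $Sp(m)$, and exceeds $1$ otherwise. The two index bounds therefore leave only $SU(m)^2$ on $\C^{m\times m}$, and $Sp(m)\times Sp(l)$ on $\HH^{m\times l}$ with $l=m$ or $m-1$.

In the symplectic case, $\bar\beta=0$ forces $Sp(m)$ to act on a further summand, which is $\Lambda^2_0$ or a sum of copies of $\HH^m$. Each of the two summands gives a Hermitian $m\times m$ matrix that is invariant under the other factors. Generically the first has distinct eigenvalues, and in its eigenbasis the second has no zero entries. Their common stabiliser in $Sp(m)$ embeds in $Sp(1)$, so it cannot contain $\fh$.

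In the unitary case the two factors act on nothing else, and $K=SU(m)^2$.

\head{Simple groups.} If $K$ is simple and $h\le1$, then Proposition \ref{simple} applies when $K$ is small, and Proposition \ref{stage} applies with $K_1=1$ when it is not. So from now on $h\ge2$. In particular the theorem holds for all representations with principal isotropy of dimension at most one.

Polar representations are settled. So are the sums of $k<m$ standard representations of $SO(m)$, $SU(m)$ or $Sp(m)$. For these, the first fundamental theorem identifies $R$ with the ring for $O(k)$, $U(k)$ or $Sp(k)$ acting on square matrices. The following cases remain:
\begin{enumerate}
\item $SU(2r)$ on $\Lambda^2\C^{2r}$, and $Spin(12)$ on $\HH^{16}$;
\item the other small representations of $G_2$ and of $Spin(m)$, for $7\le m\le10$;
\item $SU(m)^2$ on $\C^{m\times m}$, and $SU(6)$ on $\Lambda^3\C^6$;
\item $F_4$ on $2\R^{26}$;
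\item $E_7$ on $\HH^{28}$, and its slice $E_6$ on $\C^{27}$.
\end{enumerate}

\head{Cases 1 and 2.} We enlarge $V$ to an entry $V'$ of \eqref{table} and extend functions from its walls.

In case 1, add the standard representation. Here $H^0=\Gamma_1\cdots\Gamma_r$ is a product of commuting root subgroups, with $r=3$ for $Spin(12)$. At a principal point of $V$, the slice of $V'$ is $\HH^r$ with the product action.

In case 2, choose $V'$ with at most two vector summands for $Spin(7)$, and with $a,b,c\le3$ for $Spin(8)$. Put $r=1$ and let $\Gamma_1$ be a long root subgroup. It is a wall group of $V'$, by Lemma \ref{generic}(ii). The group $H^0$ is $SU(2)$, $SU(3)$, $G_2$, $SU(4)$ or $Spin(7)$, with embedding index one, so we may take $\Gamma_1\subset H$.

Call the conjugates of $\Gamma_1\cdots\Gamma_k$, for $0\le k\le r$, the \emph{corner groups} of rank $k$. For a corner group $\Gamma$, the action of $N(\Gamma)/\Gamma$ on $V'^\Gamma$ has finite principal isotropy. So its variety $M_\Gamma$ is normal.

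\begin{lemma}\label{corner}
Let $\Gamma$ be a corner group. Suppose that a slice of $V'^\Gamma$ of cohomogeneity two has two walls, with groups $\Gamma'$ and $\Gamma''$, and that $\Gamma\Gamma'$ and $\Gamma\Gamma''$ are corner groups. Then $\Gamma\Gamma'\Gamma''$ is a corner group.
\end{lemma}

\begin{proof}
Both wall groups have embedding index one in $K$, so the slice carries the product action. They therefore belong to orthogonal long roots. Also, $\C^2\otimes\C^2$ occurs equally often in $V'^\Gamma_\C$ and in $\fk_\C^\Gamma$.

The group $G_2$ has no orthogonal long roots. For $Spin(m)$ and $\Gamma=1$, there are two kinds of pair. For $\{e_1\pm e_2\}$, the two multiplicities are the number of vector summands and $m-4$. For $\{e_1+e_2,e_3\pm e_4\}$ with $m\ge9$, they are one sixteenth of the dimension of the spinor summands, and $4$. For $m=8$ the second kind is related to the first by triality. In case 2 the multiplicities never agree, so the hypothesis is never met.

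For $SU(2r)$, all sets of $k$ orthogonal roots are conjugate, and the claim is clear. For $Spin(12)$ and $\Gamma=1$, only the second kind of pair occurs, and all such pairs are conjugate. There are two classes of triples $\{e_1+e_2,e_3+e_4,e_5\pm e_6\}$. If $\Gamma$ has rank one, the multiplicity in $V'^\Gamma_\C$ is $4$ for one class and $0$ for the other, and this singles out the class of $H^0$. If $\Gamma$ has rank two, only one corner group of rank three contains it.
\end{proof}

Let $f_r$ be a function on $M_\Gamma$ for $\Gamma$ of rank $r$. By descending induction, we construct functions $f_k$ on the varieties $M_\Gamma$ of rank $k$. Each is transported to all conjugates of $\Gamma$. We require that $f_k=f_{k+1}$ on the real zero level of $V'^{\Gamma\Gamma'}$, for every corner group $\Gamma\Gamma'\supset\Gamma$ of rank $k+1$.

These corner groups give wall leaves of $M_\Gamma$. Let $D$ be the union of their closures. Then $f_{k+1}$ is a regular function on the normalisation of $D$. A leaf of codimension four in $M_\Gamma$ that lies in $D$ is real, by Lemma \ref{real}(ii). Near it, up to a smooth factor and a finite quotient, $M_\Gamma$ is a product of two normal surfaces, and $D$ is one axis or both. If $D$ is one axis, it is normal. If it is both, the two values at the origin agree, because by Lemma \ref{corner} each equals $f_{k+2}$. So Lemma \ref{extend} provides $f_k$.

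Thus $R(V',K)\to R(V'^\Gamma,N(\Gamma))$ is onto for $\Gamma=\Gamma_1\cdots\Gamma_r$. Restricting to the summand $V$ shows that $R(V,K)\to R(V^\Gamma,N(\Gamma))$ is onto. It is injective because $\Gamma\subset H$, and its target is normal by minimality. This settles cases 1 and 2. In case 1 we used the theorem only for finite principal isotropy.

\head{Case 3.} Let $(K',V')$ now be the matching representation of case 1, with principal isotropy group $H'$. Then $V$ is the fixed space in $V'$ of a circle in $H'$, and $K$ acts on it as the centraliser of that circle. Moreover $V^H=V'^{H'}$. Both normalisers act on this space through the same group: $T^{m-1}\rtimes S_m$ on diagonal matrices, or $SU(2)^3\rtimes S_3$ on $(\C^2)^{\otimes3}$. So there are restriction maps
\[
R(V',K')\longrightarrow R(V,K)\longrightarrow R(V'^{H'},N(H')).
\]
By Lemma \ref{restrict}, the second is injective and the composite is an isomorphism. Hence $R(V,K)$ is normal.

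\head{Case 4.} Here $V$ consists of pairs of traceless Hermitian octonionic $3\times3$ matrices. A subgroup $\Gamma=SU(2)$ of $H^0=SU(3)$ fixes the quaternionic pairs, and its normaliser acts on them through $Sp(3)$. It suffices to show that restriction is onto.

The target is generated by the traces of $w+w^*$, where $w$ is a word in $q_1,p_1,q_2,p_2$ and $w^*$ is its reverse \cite{Pro76}. By Cohn's theorem \cite{Coh54}, $w+w^*$ is a Jordan polynomial in the four variables and the tetrad $t=q_1p_1q_2p_2+p_2q_2p_1q_1$. The tetrad is alternating modulo Jordan polynomials, so
\[
4t\equiv[q_1,p_1][q_2,p_2]+[q_2,p_2][q_1,p_1].
\]
On the zero level we have $[q_2,p_2]=-[q_1,p_1]$, and the right side equals $-2[q_1,p_1]^2$. This is a reversible expression in two variables, hence a Jordan polynomial. So every generator is the trace of a Jordan polynomial in $q_1,p_1,q_2,p_2$. Such traces are restrictions of $F_4$-invariants.

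\head{Case 5.} It suffices to treat $E_7$. Here $W=\C^{56}\otimes\C^4$, with $\C^4=\C^2\otimes\C^2$. The quaternionic scalars $Sp(1)$ act on the first factor $\C^2$, and the group $SL_2(\C)$ of Lemma \ref{real} acts on the second. A root subgroup $\Gamma\subset H=Spin(8)$ gives a grading
\[
\C^{56}=\C^{12}_{-1}\oplus\C^{32}_0\oplus\C^{12}_1.
\]
The ring $S=R(V^\Gamma,Spin(12))$ is normal, by case 1, and $R\subset S$. We prove that $R=S$.

By Lemmas \ref{restrict} and \ref{glue}(iii), $S$ is the ring of $SU(2)^3\rtimes S_3$-invariants on the zero scheme for $V^H=(\C^2)^{\otimes3}$. Hence $O_4(\C)$ acts on $S$ and preserves $R$. In particular the two factors $\C^2$ can be interchanged.

\begin{lemma}\label{bott}
The $R$-module $S$ is generated by irreducible $SO_4(\C)$-submodules, each of which has integer spin at most $3$ for one of the two factors.
\end{lemma}

\begin{proof}
We use the geometric technique of Kempf and Weyman \cite{Wey03}. Let $P\subset K_\C$ be the parabolic subgroup that preserves $W_{\ge0}$, and put $\hat W=K_\C\times_PW_{\ge0}$. Then $\C[\hat W]^K=\C[W_0]^{Spin(12)}$, which maps onto $S$. In $K_\C/P\times W$, the subvariety $\hat W$ has a Koszul resolution by the homogeneous bundles
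\[
\Lambda^jW_1=\bigoplus_{|\pi|=j}S_\pi\C^{12}\otimes S_{\pi'}\C^4,
\]
where $\pi'$ is the conjugate partition.

Write weights as $(a;v)$, where $a$ is the grading and $v$ is a weight of $D_6$. The inner product is $aa'/2+v\cdot v'$. The roots are $(\pm2;0)$, the roots of $D_6$, and the vectors $(\pm1;\pm\frac12,\dots,\pm\frac12)$ with a parity condition. Also $\rho=(17;5,4,3,2,1,0)$. An irreducible summand of $\Lambda^jW_1$ has highest weight $\nu=(-j;v)$, with $|v_i|\le\pi_i\le4$. By Bott's theorem it has cohomology only if $\nu+\rho=w(\lambda+\rho)$ with $\lambda$ dominant. The cohomology then lies in degree $\ell(w)$ and has highest weight $\lambda$.

If $j\ge18$, the root $(2;0)$ is among those inverted, and comparing gradings gives $j\ge\ell(w)+1$. If $j=17$, the weight $\nu+\rho$ is singular.

Let $1\le j\le16$. The pairing of $\nu+\rho$ with a root of nonzero grading is at most $16$. Its pairing with a root of $D_6$ is at most $v_1+v_2+9\le17$. But the pairing of $\lambda+\rho$ with the highest root is at least $17$, with equality only for $\lambda=0$. So $\lambda=0$ and $v_1=v_2=4$. Comparing gradings gives $\ell(w)=j$. The action of the centre of $K$ shows that $j$ is even.

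Thus $H^i(\Lambda^jW_1)=0$ for $i>j$. It follows that $\C[\hat W]$ is generated over $\C[W]$ by lifts of the spaces $H^j(\Lambda^jW_1)$, all of which are $K$-invariant. Taking invariants, $S$ is generated over $R$ by $1$ and by images of modules $S_{\pi'}\C^4$, with $j\le16$ even and $\pi'_4\ge2$.

The spin of such a module under the first factor is at most $(\pi'_1+\pi'_2-\pi'_3-\pi'_4)/2\le4$. Spin $4$ requires $j=16$ and $\pi_3\le2$. The equation $|\nu+\rho|=|\rho|$ then forces $\pi=(4,4,2,2,2,2)$, so $\pi'=(6,6,2,2)$. The spin $4$ part of this module has spin $0$ under the second factor.
\end{proof}

Let $I\subset S$ be the ideal generated by the momentum map of $Sp(1)$, whose components lie in $R$. Let $\tau_j$ be the representation of $Sp(1)$ of spin $j$. By Lemma \ref{bott}, the symmetry between the two factors, and the graded Nakayama lemma, it remains to prove the following.

\begin{lemma}
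For $j=0,1,2,3$, the $\tau_j$-isotypic part of $S$ lies in $R+I$.
\end{lemma}

\begin{proof}
The group $SU(2)^3\times Sp(1)$ acts on $V^H$ as $SO(4)\times SO(4)$ on real $4\times4$ matrices. This action is polar, with the diagonal matrices $\fa$ as a section, and Lemma \ref{glue}(iii) applies to it. So a $\tau_j$-valued covariant with components in $S$ vanishes modulo $I$ as soon as it vanishes on $\fa\oplus\fa$.

The space $\fa$ is also a section for the polar action of $E_7\times Sp(1)$ on $V$, whose Weyl group $\Pi$ has type $F_4$. The pointwise stabiliser of $\fa$ projects onto the quaternion group $Q_8\subset Sp(1)$, and $\Pi$ projects onto $N(Q_8)/Q_8=S_3$. Both facts are visible in the matrix model. The kernel $\Pi_0$ has type $D_4$. It is generated by the reflections of multiplicity eight, which are realised in $E_7$. For $j=0,1,2,3$, the $S_3$-module $\tau_j^{Q_8}$ is respectively trivial, zero, two-dimensional irreducible, and the sign.

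Put $B=\C[\fa\oplus\fa]^{\Pi_0}$. Let $B'\subset B$ be spanned by the components of the restrictions of $E_7\times Sp(1)$-equivariant polynomial maps $W\to\tau_j$, for $j\le3$. Each irreducible $S_3$-module occurs exactly once in the list above, so it suffices to show that $B'=B$.

Identify $\tau_2$ with the traceless symmetric $3\times3$ matrices, so that $\tau_2^{Q_8}$ is the diagonal. Note that $\mathfrak{so}(\tau_2)=\tau_1\oplus\tau_3$. All products of $S_3$-types are then realised by inner products, the Jordan product, the wedge product and the action of $\mathfrak{so}(\tau_2)$ on $\tau_2$. Hence $B'$ is a subalgebra. It is also stable under polarisation.

By Chevalley restriction, $B'$ contains $\C[\fa]^\Pi$. The quartic form on $\C^{56}$ gives a nonzero covariant $c:V\to\tau_2$. In coordinates for $D_4$, its components on $\fa$ span the two remaining basic invariants of $\Pi_0$,
\[
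u_1=x_1x_2x_3x_4,\qquad u_2=\textstyle\sum x_i^4+\mathrm{const}\cdot(\sum x_i^2)^2.
\]
So $B'$ contains the algebra $B_0$ generated by the polarisations of $\C[\fa]^{\Pi_0}$. By a theorem of Wallach and Hunziker (\cite{Hun97}; see \cite[Section 2]{LMP06}), $B$ is generated by $B_0$ and
\[
t(x,y)=\textstyle\sum_i y_i^3\,\partial_iu_1(x).
\]

Pair $\nabla c(x)$ with $\nabla c(y)$ and project to $\Lambda^2\tau_2$. The gradients of the $Q_8$-invariant components of $c$ are tangent to $\fa$, because $\fa$ is the fixed space of its stabiliser. So this covariant restricts to a nonzero multiple of
\[
\nabla u_1(x)\cdot\nabla u_2(y)-\nabla u_2(x)\cdot\nabla u_1(y)\equiv4\big(t(x,y)-t(y,x)\big)\pmod{B_0}.
\]

Finally, $t(x,y)+t(y,x)\in B_0$. To see this, regard $t$ as a linear map on $S^3\C^2\otimes S^3\C^2$. For $a\in\C^2$ and $b\in S^2\C^2$, it sends $a^3\otimes ab$ to a product of polarisations of $u_1$ and $\sum x_i^2$. These tensors span the kernel of the invariant pairing on $S^3\C^2$. The pairing is skew, so its kernel contains all symmetric tensors. Therefore $t\in B'$, and $B'=B$.
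\end{proof}

No counterexample remains, and Theorem \ref{normal} is proved.

\section{Cotangent lifts for orbit spaces}\label{smooth}

We return to a proper action of $G$ on $Q$. The dimension of the stratum through a point of $\bar Q$ is determined by $C^\infty(\bar Q)$. Indeed, let $(L,U)$ be the slice, and consider a smooth curve in $\bar Q$ through the point. Along it, the nonnegative function $|u|^2$ vanishes to second order. Hence so does every homogeneous invariant of $U$ of positive degree. The velocities of smooth curves therefore form exactly the tangent space of the stratum.

It follows that diffeomorphisms of orbit spaces preserve the principal stratum and the \emph{boundary strata}, meaning those of codimension one. Near a boundary stratum, $\bar Q$ is a manifold with boundary, with defining function $t=|u|^2$.

A \emph{symmetric $k$-tensor} on $\bar Q$ is a symmetric multilinear map $\sigma:C^\infty(\bar Q)^k\to C^\infty(\bar Q)$ that is a derivation in each argument. Such maps are local. Call $\sigma$ \emph{admissible} if, near each point of a boundary stratum,
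\begin{equation}\label{admissible}
\sigma(\underbrace{t,\dots,t}_{j},f_{j+1},\dots,f_k)\ \text{ is divisible by }\ t^{\lceil j/2\rceil}
\end{equation}
for all $j$ and all functions $f_i$. This condition does not depend on the defining function. It involves only the smooth structure of $\bar Q$.

\begin{theorem}[Lifting of Symmetric Tensors]\label{lift}
Let $G$ act properly on $Q$. A symmetric $k$-tensor on $Q/G$ is induced by a smooth $G$-invariant section of $S^kTQ$ if and only if it is admissible.
\end{theorem}

\begin{proof}
An invariant function is divisible by $t^{\lceil j/2\rceil}$ exactly when it vanishes to order $j$ along $u=0$. Since $dt$ vanishes there, the condition is necessary. For the converse, tubes and partitions of unity reduce us to a ball in a representation $V$ of a compact group $K$.

Suppose first that $\sigma$ preserves $\R[V]^K$. It defines a regular function $s$ on $T^*X_{\rm pr}$. Over a real point of a boundary stratum, \eqref{luna} identifies $M$ with $T^*\C^{n-1}\times\C^2/\pm1$. In coordinates $(r,p_r)$ on $\C^2$ we have $t=r^2$, and the momentum conjugate to $t$ is $p_t=p_r/2r$. So $t^{\lceil j/2\rceil}p_t^j$ is regular, and by \eqref{admissible} so is $s$. Such real points are Zariski dense in each stratum of codimension one. By Lemma \ref{real}(i), $s$ therefore has no polar divisor on $M$. By Theorem \ref{normal}, $s\in R$. This says that $\sigma$ has an invariant polynomial lift.

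Now let $\sigma$ be smooth. Taking Taylor series at $0$ of its values on invariant polynomials splits it into homogeneous polynomial tensors. These are admissible. Indeed, \eqref{admissible} says that $\sigma(f_1,\dots,f_k)$ vanishes to order $j$ along the preimage in $V$ of a boundary stratum, whenever the invariant polynomials $f_1,\dots,f_j$ vanish there. The preimage is a cone, so this property passes to each homogeneous Taylor term. Hence $\sigma$ has a formal lift at $0$. The same argument, applied to slices, gives a formal lift at every point.

Let $f_1,\dots,f_m$ generate $\R[V]^K$. By \cite{Sw75} and the chain rule, $\sigma$ is determined by its values on these. A lift is thus a solution $\tilde\sigma$ of
\[
\tilde\sigma(df_{i_1},\dots,df_{i_k})=\sigma(f_{i_1},\dots,f_{i_k}).
\]
This is a linear system with polynomial coefficients and a smooth right side. By Malgrange's theorem \cite[Chapter VI]{Tou72}, such a system has a smooth solution if it has a formal solution at every point. Average that solution over $K$.
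\end{proof}

\begin{theorem}[The Lerman--Montgomery--Sjamaar Conjecture]\label{main}
Let $G$ and $G'$ act properly on $Q$ and $Q'$. Let $\mathcal P$ and $\mathcal P'$ be the reduced spaces of $T^*Q$ and $T^*Q'$ at zero momentum. Suppose that $\phi:Q/G\to Q'/G'$ is a homeomorphism with $\phi^*C^\infty(Q'/G')=C^\infty(Q/G)$.

Then the cotangent lift of $\phi$ over the principal stratum extends uniquely to a homeomorphism $\Phi:\mathcal P\to\mathcal P'$ covering $\phi$, and
\[
\Phi^*:C^\infty(\mathcal P')\longrightarrow C^\infty(\mathcal P)
\]
is an isomorphism of Poisson algebras. The assignment $\phi\mapsto\Phi$ respects composition.
\end{theorem}

\begin{proof}
Let $\Phi_0$ be the cotangent lift over the principal stratum. Its domain is dense, so a continuous extension is unique and may be constructed locally. We may therefore take $Q'$ to be a ball in a representation $V'$ of a compact group $K'$.

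Choose generators $g_1,\dots,g_m$ of $\R[T^*V']^{K'}$ that are homogeneous in the momentum. The map $g=(g_1,\dots,g_m)$ is proper, and it embeds $T^*V'/K'$ as a closed subset of $\R^m$. By \cite{Sw75}, every smooth function on $\mathcal P'$ is locally a smooth function of $g$.

Each $g_i$ is an invariant symmetric tensor field, and so defines an admissible tensor on $Q'/G'$. Transport this tensor by $\phi$, and lift it to $Q$ by Theorem \ref{lift}. The result is a smooth function on $\mathcal P$ that extends $g_i\circ\Phi_0$. By density and closedness, these functions together take values in $g(\mathcal P')$, over the base point prescribed by $\phi$. They define a smooth extension $\Phi$ of $\Phi_0$.

The same construction for $\phi^{-1}$ gives a smooth inverse. Brackets and compositions are respected on a dense set, and hence everywhere.
\end{proof}

The Poisson algebra determines the symplectic strata \cite{SL91}. So $\Phi$ maps each stratum symplectomorphically onto a stratum.

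\head{Example (the half-line)} Suppose that $Q/G$ is diffeomorphic to $[0,\infty)$, with coordinate $t$. The admissible tensors are generated over $C^\infty([0,\infty))$ by $b=tp_t$ and $c=tp_t^2$. So the reduced space is the cone $\{tc=b^2,\ t\ge0,\ c\ge0\}$, whatever the group. For $SU(2)$ acting on $\HH$, its complexification is the branch $\Sigma_+$ of Section \ref{finite}. The other branch contains the image of no nonzero real point.

\section{Conclusion}

The reduced space of a cotangent bundle at zero momentum can be constructed from the orbit space alone. Its fibrewise polynomial functions are the admissible symmetric tensors (Theorem \ref{lift}), and diffeomorphisms of orbit spaces lift to it (Theorem \ref{main}). Both facts rest on the normality of linear reduced cotangent bundles (Theorem \ref{normal}).

Three questions are left open. First, the proof of normality uses lists of representations and treats $F_4$ and $E_7$ separately, and a uniform argument would be preferable. Second, Theorem \ref{lift} does not say when a tensor of degree two has a positive definite lift. An answer would characterise the kinetic energies that arise by reduction. Third, at nonzero momentum the reduced space depends on more than the orbit space, even for free actions. It remains to find the additional data that determine it in the singular case.

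\end{document}
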